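# MODULAR SYMBOLS MODULO $\ell$ WITH A FIXED DENOMINATOR

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazur and Rubin conjectured that the modular symbols of an elliptic curve at the fractions $a/q$, with a single denominator $q$, become equidistributed modulo a prime $\ell$ as $q\to\infty$. We prove this for all $q$ outside a set with $X^{o(1)}$ elements up to $X$. The result follows from an estimate for Kloosterman sums twisted by a modular pseudo-measure with non-zero periods. The same estimate gives the equidistribution modulo one of irrational multiples of Dedekind sums, for individual denominators outside an equally small set. We do not prove that the exceptional set is finite.

## 0. Introduction

A modular symbol is a sum of local contributions along a continued fraction [Ma]. Manin and Marcolli [MaMar1], [MaMar2] used this to move modular symbols to the boundary of the upper half-plane, where they become *pseudo-measures*, and recovered $L$-series by integrating over that boundary. Such integrals mix all denominators. Twisted $L$-values and $p$-adic measures, on the other hand, involve one denominator at a time. This leads to the question:

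*How are the values of a modular pseudo-measure distributed on the fractions with a given denominator?*

For the archimedean size of modular symbols, Mazur and Rubin predicted a Gaussian law (cf. [MazRu]). It was proved on average by Petridis and Risager [PeRi], and recently for every denominator by Kim and Lee [KiLe].

Their second prediction, recorded as Conjecture B in [LeSu], concerns residues. Let $E/\mathbf Q$ be an elliptic curve and $\ell$ an odd prime of good ordinary reduction with $E[\ell]$ irreducible. Then the symbols $[a/q]^\pm$, $(a,q)=1$, should become equidistributed modulo $\ell$ as $q\to\infty$.

Lee and Sun [LeSu], and Constantinescu and Nordentoft [CoNo], proved this after averaging over all $q\le X$. The latter paper also treats some Eisenstein cases without averaging. He and Yan [HeYa] showed that every admissible residue is attained when $q$ is a high power of a fixed prime. The method of [KiLe] discards the middle of the continued fraction. This does not affect the Gaussian law, but it loses all information about residues.

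We prove the following (Corollaries 5.2 and 5.3). *For $0<\beta\le1/2$, the number of $q\le X$ for which the distribution of $[a/q]^\pm$ modulo $\ell$ deviates from the uniform one by more than $\beta$ is at most*
$$X^{C\log(1/\beta)/\log\log X},\qquad C=C(E,\ell).$$
No hypothesis of ordinarity is needed. For fixed $\beta$, this bound has the same shape as the maximal order of the divisor function. Hence the conjectured distribution holds for almost all members of *any* set of at least $X^\varepsilon$ denominators up to $X$. Examples are the primes, the values of a polynomial, and the integers in $[X,X+X^\varepsilon]$.

Corollary 5.4 is the analogous statement for Dedekind sums modulo one. Their equidistribution was proved with averaging over denominators by Vardi [Va] and Myerson [My].

The conjecture for *every* $q$ remains open. Our theorem says nothing about a sequence as thin as the powers of one prime.

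The proof runs as follows. If a denominator is exceptional, it is also exceptional for about $(\log X)^{8/5}$ Hecke translates of the pseudo-measure. These translates are built from two fixed primes and have a small common level. We cut the geodesic from $\infty$ to $a/q$ into two long ends and a short middle. The ends become the vertices of a graph, and the middle becomes the label of an edge. If there are many exceptional denominators, the labels met by a random walk on this graph are almost independent. The bias then forces them to correlate, for many translates at once, with the two endpoints of the walk. There are too few pairs of endpoints for this to happen. What makes the count work is a spectral gap that is uniform over combinations of the translates.

Several ingredients have precedents. Cutting a continued fraction into two ends, related by $a\mapsto a^{-1}\bmod q$, is used in [Sh] and [KiLe]. Amplifying one large exponential sum by its multiplicative translates goes back to Kloosterman and is central in [BGK]. The congruence subgroup property is used to separate translates of a non-congruence character in [CDT] and [HeYa].

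Section 1 states the main estimate and recalls Ihara's lemma. Section 2 introduces the weight of a character. Section 3 constructs the translates and proves the uniform gap. Section 4 contains the random walk argument, and Section 5 the conclusions.

## 1. Pseudo-measures and their characters

**1.1. Conventions.** We put $\Gamma=SL(2,\mathbf Z)$, $G=GL^+(2,\mathbf Q)$ and $e(t)=e^{2\pi it}$. The upper half-plane is $\mathbf H$, and $\operatorname{Avg}$ denotes an arithmetic mean. Levels $N,M$ are always multiples of $6$, which costs no generality.

Let $\Sigma_q$ be the set of reduced fractions $x=a/q$ in $[0,1)$, also viewed in $\mathbf Q/\mathbf Z$. For such $x$ put
$$\gamma_x=\begin{pmatrix}a&*\\ q&d\end{pmatrix}\in\Gamma,\quad 0\le d<q,\qquad x^*=d/q .$$
The Dedekind sum $s(a,q)$ is written $s(x)$.

**1.2. Pseudo-measures.** Following [MaMar2], a pseudo-measure with values in an abelian group $W$ is a map $\mu:\mathbf P^1(\mathbf Q)^2\to W$ with
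$$\mu(\alpha_1,\alpha_2)+\mu(\alpha_2,\alpha_3)=\mu(\alpha_1,\alpha_3).$$
The group $G$ acts by $(\mu g)(\alpha_1,\alpha_2)=\mu(g\alpha_1,g\alpha_2)$. We call $\mu$ *modular of level $N$* if it is fixed by $\Gamma_1(N)$. In that case
$$\psi_\mu(\delta)=\mu(\alpha,\delta\alpha)$$
does not depend on $\alpha$. It is a homomorphism $\Gamma_1(N)\to W$ which kills the unipotent elements. Its image $W_\mu$ is the *period group* of $\mu$.

By the theorem of Fricke and Wohlfahrt [Wo], for $N\mid M$ the group $\Gamma(N)$ is generated by $\Gamma(M)$ and unipotent elements. Hence $W_\mu=\psi_\mu(\Gamma(M))$ for all such $M$.

**1.3. Theorem.** *Let $F:\mathbf Q/\mathbf Z\to\mathbf C$ be one of the following functions:*

*(A) $F(x)=e(\mu(\infty,x))$, where $\mu$ is a modular pseudo-measure with values in $\mathbf R/\mathbf Z$ and $W_\mu\neq0$;*

*(B) $F(x)=e(12\theta s(x))$, where $\theta$ is irrational.*

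*There is $C=C(F)$ with the following property. Let $X\ge20$, $0<\beta\le1/2$, and let $h,h'$ be integers with $|h|,|h'|\le X^{1/2}$. Then*
$$\Big|\operatorname*{Avg}_{x\in\Sigma_q}F(x)\,e(hx+h'x^*)\Big|\le\beta \tag{1.1}$$
*for all $q\in(X,2X]$, with at most $X^{C\log(1/\beta)/\log\log X}$ exceptions.*

The proof is completed in 5.1.

**1.4. The group of characters.** Put
$$\mathcal H=\varinjlim_M\operatorname{Hom}(\Gamma(M),\mathbf R/\mathbf Z).$$
Thus a character is zero in $\mathcal H$ exactly when it vanishes on a congruence subgroup. The group $G$ acts on the right by $(\psi g)(\delta)=\psi(g\delta g^{-1})$.

Call a right $G$-module *smooth* if each of its elements is fixed by a congruence subgroup. The module $\mathcal H$ is smooth. By strong approximation, the action of $SL(2,\mathbf Q)$ on a smooth module extends by continuity to $SL(2,\mathbf A_f)$.

For a prime $r$ we write $G_r=SL(2,\mathbf Q_r)$ and $K_r=SL(2,\mathbf Z_r)$, and $K_r(j)$ for the principal congruence subgroup of level $r^j$. The *depth* of an invertible matrix is
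$$D_r(g)=\operatorname{ord}_r\det g-2\min_{i,j}\operatorname{ord}_r g_{ij}.$$
We have $gK_r(j+D_r(g))g^{-1}\subset K_r(j)$.

Let $\mathcal H_0(M)$ be the compact group of characters of $\Gamma(M)$ which kill the unipotent elements. By 1.2, it embeds in $\mathcal H$.

We need the enhanced form of Ihara's lemma due to Calegari, Dimitrov and Tang [CDT, Lemma 4.6.3]:

*Let $\ell,r$ be primes, $r\nmid M$, and $A=\operatorname{diag}(r,1)$. If homomorphisms $\psi,\psi':\Gamma(M)\to\mathbf Z/\ell$ satisfy $\psi'(\delta)=\psi(A\delta A^{-1})$ on $\Gamma(Mr)$, then $\psi$ vanishes on a congruence subgroup.*

**1.5. Lemma.** *Let $0\ne\psi\in\mathcal H_0(M)$ and $r\nmid M$. The stabilizer of $\psi$ in $G_r$ is $K_r$.*

**Proof.** The stabilizer contains $K_r$, which is a maximal subgroup of $G_r$. Suppose that it is all of $G_r$. The $G_r$-fixed elements form a closed subgroup of $\mathcal H_0(M)$, and this is a compact abelian Lie group. We may therefore assume that $\psi$ has prime order $\ell$.

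The element $\psi A\in\mathcal H_0(Mr)$ is fixed by $G_r$, and by the level $M$ subgroup of $\prod_{p\ne r}K_p$. Hence it is fixed by $\Gamma(M)$. Since $\mathcal H_0(Mr)$ embeds in $\mathcal H$, the homomorphism $\psi A:\Gamma(Mr)\to\mathbf Z/\ell$ is itself invariant under conjugation by $\Gamma(M)$.

As $r\ge5$, the quotient $\Gamma(M)/\Gamma(Mr)=SL(2,\mathbf F_r)$ is perfect with trivial Schur multiplier. So $\psi A$ extends to a homomorphism $\psi':\Gamma(M)\to\mathbf Z/\ell$. Ihara's lemma now gives $\psi=0$, a contradiction. ∎

## 2. The weight of a character

**2.1. Sections.** Let $U$ be a function on $\mathbf H$ invariant under a congruence subgroup. Denote by $\langle U\rangle$ its mean value over the quotient, for the hyperbolic area, and put $\|U\|=\langle|U|^2\rangle^{1/2}$. These do not depend on the subgroup and are unchanged by the action of $G$. Selberg's theorem [Se] says that
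$$\|U-\langle U\rangle\|^2\le\tfrac{16}{3}\|\nabla U\|^2. \tag{2.1}$$

A *section* of $\psi\in\mathcal H$ is a locally Lipschitz function $u:\mathbf H\to\mathbf C$ such that $u(\delta z)=e(\psi(\delta))u(z)$ for all $\delta$ in some congruence subgroup. Define the *weight* of $\psi$ by
$$\operatorname{wt}(\psi)=\inf\big\{\|\nabla u\|+\|1-|u|\,\|\ :\ u\text{ is a section of }\psi,\ |u|\le1\big\}.$$
It lies in $[0,1]$.

**2.2. Proposition.** *(a) The weight is invariant under $G$ and $SL(2,\mathbf A_f)$, and $\operatorname{wt}(\psi\pm\psi')\le\operatorname{wt}(\psi)+\operatorname{wt}(\psi')$.*

*(b) If $\psi$ is a character of $\Gamma(M)$, the spectrum of the Laplacian on $L^2(\Gamma(M)\backslash\mathbf H,\psi)$ lies in $[\operatorname{wt}(\psi)^2/25,\infty)$.*

*(c) If $\psi\ne0$ in $\mathcal H$, then $\operatorname{wt}(\psi)>0$.*

**Proof.** (a) Use the sections $u\circ g$, $\bar u$ and $uu'$. On a given element of $\mathcal H$, an adelic matrix acts as some rational one.

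(b) Let $u$ be a smooth section, compactly supported modulo $\Gamma(M)$, with $\|u\|=1$ and $\|\nabla u\|=\varepsilon$. Put $U=|u|$. By (2.1),
$$\|U-1\|^2=2-2\langle U\rangle\le2(1-\langle U\rangle^2)=2\|U-\langle U\rangle\|^2\le16\varepsilon^2 .$$
The section $u/\max(1,|u|)$ shows that $\operatorname{wt}(\psi)\le5\varepsilon$.

(c) We use a tensor square argument familiar from property (T), cf. [BeVa]. Let $\psi$ be defined on $\Gamma(M_0)$. Suppose that $u$ is a section on $\Gamma(M)$, $M_0\mid M$, with $|u|\le1$ and $\|\nabla u\|+\|1-|u|\,\|\le\varepsilon\le1/30$.

The finite group $\Gamma(M_0)/\Gamma(M)$ acts unitarily on such sections by $(\gamma u)(z)=e(\psi(\gamma))u(\gamma^{-1}z)$. The invariant function $U_\gamma=(\gamma u)\bar u$ satisfies $\|\nabla U_\gamma\|\le2\varepsilon$ and $\|U_\gamma\|\ge1-2\varepsilon$. Hence $|\langle U_\gamma\rangle|\ge1-7\varepsilon$ by (2.1).

Write $u=\sum u_\rho$ for the isotypic decomposition. Schur's orthogonality relations give
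$$\frac12<\operatorname*{Avg}_\gamma|\langle U_\gamma\rangle|^2\le\sum_\rho\frac{\|u_\rho\|^4}{\dim\rho}\le\max_\rho\frac{\|u_\rho\|^2}{\dim\rho}.$$
So $\|u_\rho\|^2>1/2$ for some one-dimensional $\rho$. Moreover $\|\nabla u_\rho\|\le\varepsilon$, and $u_\rho$ transforms under the whole of $\Gamma(M_0)$ by the character $e(\psi)\bar\rho$.

The closure of $\Gamma(M_0)$ in $SL(2,\widehat{\mathbf Z})$ has finite abelianization. Thus $\rho$ belongs to a finite set independent of $M$. Each of the characters $e(\psi)\bar\rho$ is non-trivial, since $\psi\ne0$ in $\mathcal H$. The corresponding Laplacian on $\Gamma(M_0)\backslash\mathbf H$ has no kernel, and its spectrum below $1/4$ is discrete. It is therefore bounded below by a positive constant, and so is $\varepsilon$. ∎

**2.3. Lemma.** *For $T\ge1$ there is a function $\Phi_T:\Gamma\to[0,1]$ with the following properties.*

*(a) $\Phi_T(\gamma)=1$ if $\operatorname{dist}(i,\gamma i)\le\log T$, and $\sum_\gamma\Phi_T(\gamma)\ll T$.*

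*(b) If $\psi$ is a character of $\Gamma(M)$ of weight at least $w_0>0$, and $\sigma\in\Gamma$, then*
$$\Big|\sum_{\delta\in\Gamma(M)}\Phi_T(\delta\sigma)\,e(\psi(\delta))\Big|\ll T^{1-c},\qquad c=w_0^2/25 .$$
*The implied constant depends only on $w_0$.*

**Proof.** Let $\Delta$ be the hyperbolic disc of radius $1/10$ about $2i$. Its translates by $\Gamma/\{\pm1\}$ are disjoint. Let $\Phi_T(\gamma)$ be the proportion of pairs $(z,z')\in\Delta^2$ with $\operatorname{dist}(z,\gamma z')\le\log T+2$. Then (a) is clear.

Put $u_\sigma=|\Delta|^{-1}\sum_\delta e(\psi(\delta))1_{\delta\sigma\Delta}$. This element of $L^2(\Gamma(M)\backslash\mathbf H,\psi)$ has norm $|\Delta|^{-1/2}$ for the unnormalized area. The sum in (b) is the scalar product of $Ru_\sigma$ with $u_1$, where $R$ denotes integration over the disc of radius $\log T+2$.

The operator $R$ is a function of the Laplacian, given by the Selberg transform [Iw, Ch. 1]. By 2.2(b), the spectrum lies above $c(1-c)$. The spherical functions in this range are $O_c(e^{-ct})$ at distance $t$. Hence $\|R\|\ll T^{1-c}$. ∎

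## 3. Translates which preserve a denominator

**3.1. Parameters.** Fix $F$ as in Theorem 1.3. Let $N$ be the level of $\mu$ in case (A), and $N=6$ in case (B). Fix distinct primes $r_1,r_2$ not dividing $N$.

From now on $X$ is large. All implied constants and $o(1)$ terms depend only on $F,r_1,r_2$. Put
$$\mathcal L=\log X,\quad n=\lfloor\mathcal L^{1/5}\rfloor,\quad L=n^4,\quad\mathcal T=\{1,\dots,L\}^2,$$
$$M=N(r_1r_2)^{3L},\qquad Z=\exp(\mathcal L^{9/10}).$$
Then $M\mathcal L=Z^{o(1)}$, while $Z^{\log\mathcal L}=X^{o(1)}$.

**3.2. The translates.** Given $q$, put $j_i=\operatorname{ord}_{r_i}q$. Call $r_i$ *small* if $j_i\le L$, and *large* otherwise. Let $q_0$ be the product of the $r_i^{j_i}$ over the small primes. Then $\Sigma_q$ is the disjoint union of the sets
$$\Sigma_q(b)=b+\Sigma_{q/q_0}\pmod 1,\qquad b\in\Sigma_{q_0}.$$
For $t=(t_1,t_2)\in\mathcal T$ define
$$g_t(z)=\lambda_t(z-b)+b+c_t,\qquad\lambda_t=\prod_{r_i\text{ small}}r_i^{t_i},\qquad c_t=\sum_{r_i\text{ large}}r_i^{-t_i}.$$
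We regard $g_t$ as a matrix with lower row $(0,1)$. The family $(g_t)$ depends only on $b$ and on the set of small primes, so there are at most $4M$ families.

Each $g_t$ *permutes* $\Sigma_q(b)$. Indeed, $\lambda_t$ is prime to $q/q_0$, and $t_i<j_i$ for the large primes.

The depth of $g_t$ is zero away from $r_1,r_2$, and
$$D_{r_i}(g_t)=\begin{cases}t_i+2j_i&\text{if }r_i\text{ is small},\\ 2t_i&\text{if }r_i\text{ is large}.\end{cases} \tag{3.1}$$
Thus $D_{r_i}(g_t)$ is a strictly increasing function of $t_i$ alone, with values in $[1,3L]$. In particular $g_t\Gamma(M)g_t^{-1}\subset\Gamma(N)$.

**3.3. Their characters.** In each case we define a smooth $G$-module $V$ and an element $\xi\in V$. We also define an equivariant homomorphism $p:V_0\to\mathcal H$, where $V_0$ is spanned by the differences $\xi g-\xi$.

In case (A), take $V=\mathcal H$ and $\xi=\psi_\mu$, and let $p$ be the inclusion.

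In case (B), let $V$ consist of the smooth $1$-forms on $\mathbf H$ invariant under some congruence subgroup. Take the $\Gamma$-invariant form
$$\xi=\Big(E_2(z)-\frac{3}{\pi\operatorname{Im}z}\Big)dz .$$
Put $\mathcal R(z)=\frac{12}{\pi i}\log\eta(z)$, so that $\mathcal R'=E_2$. For upper triangular $g$ we have $\xi g-\xi=d(\mathcal R(gz)-\mathcal R(z))$. Every element of $G$ is the product of an element of $\Gamma$ and an upper triangular matrix. Hence all forms in $V_0$ are holomorphic, and we may put
$$p(\omega)(\delta)=-\theta\operatorname{Re}\int_z^{\delta z}\omega\pmod 1 .$$

In both cases $\xi$ is fixed by $K_{r_1}\times K_{r_2}$, and
$$\psi_t:=p(\xi g_t-\xi)$$
is a character of $\Gamma(M)$.

**3.4. Definition.** *A function $\Psi$ on a set $\mathcal X$ of fractions is admissible of type $\psi\in\operatorname{Hom}(\Gamma(M),\mathbf R/\mathbf Z)$ if for each $\sigma\in\Gamma$ there are real numbers $\alpha,\alpha',\alpha''$, with $|\alpha|,|\alpha'|\le X^{2/3}$, such that*
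$$\Psi(x)=e\big(\psi(\delta)+\alpha x+\alpha'x^*+\alpha''\big)$$
*whenever $x\in\mathcal X$ and $\gamma_x=\delta\sigma$ with $\delta\in\Gamma(M)$.*

**3.5. Lemma.** *Let $|h|,|h'|\le X^{1/2}$ and $F_1(x)=F(x)e(hx+h'x^*)$. Suppose that $g_t$ preserves the denominator of every $x\in\mathcal X$. Then $\Psi_t(x)=F_1(g_tx)/F(x)$ is admissible of type $\psi_t$.*

**Proof.** Write $g=g_t$ and $\lambda=\lambda_t$, and fix a coset $\Gamma(M)\sigma$. For $x\in\mathcal X$ with $\gamma_x$ in this coset, the first column of $g\gamma_x$ is a primitive integral vector. So
$$g\gamma_x=\gamma'\tilde g,\qquad\gamma'=\begin{pmatrix}a'&*\\ q&d'\end{pmatrix}\in\Gamma,\qquad\tilde g=\begin{pmatrix}1&\kappa\\ 0&\lambda\end{pmatrix}.$$
The matrix $\tilde g$ has the same depths as $g$, so $\tilde g\Gamma(M)\tilde g^{-1}\subset\Gamma$. Therefore one and the same $\tilde g$ serves for the whole coset. Comparing entries, we get
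$$a'/q=gx,\qquad d'/q=(x^*-\kappa)/\lambda .$$
Both are affine functions of $x,x^*$ with slopes at most $M$, and $d'/q\equiv(gx)^*\pmod1$. This accounts for the factor involving $h,h'$.

In case (A), with $\gamma_x=\delta\sigma$,
$$\mu(\infty,gx)-\mu(\infty,x)=(\mu g-\mu)(\infty,\sigma\infty)+\psi_t(\delta).$$

In case (B), Dedekind's formula [RaGr] reads
$$\mathcal R(\gamma_xz)-\mathcal R(z)=\frac{a+d}{q}-12s(x)+\frac{6}{\pi i}\log\big(-i(qz+d)\big).$$
Apply it also to $\gamma'$ at the point $\tilde gz$, where $q\,\tilde gz+d'=(qz+d)/\lambda$. Subtracting and taking real parts gives
$$12s(gx)-12s(x)=\frac{a'+d'-a-d}{q}-\operatorname{Re}\big(\mathcal R(g\gamma_xz)-\mathcal R(\gamma_xz)\big)+\operatorname{Re}\big(\mathcal R(\tilde gz)-\mathcal R(z)\big).$$
Fix $z$ and multiply by $\theta$. The first term on the right is affine in $x,x^*$. The second is $\psi_t(\delta)$ plus a constant, modulo $1$. The third is constant. ∎

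**3.6. Proposition.** *There is $w_0>0$, independent of $X$ and of the family $(g_t)$, such that*
$$\operatorname{wt}\Big(\sum_t\epsilon_t\psi_t\Big)\ge w_0 \tag{3.2}$$
*for every non-zero vector $(\epsilon_t)\in\{0,\pm1\}^{\mathcal T}$ with $\sum\epsilon_t=0$.*

**Proof.** The character in question is $p(\nu)$, where $\nu=\sum\epsilon_t\,\xi g_t$. We isolate one term of $\nu$ by taking two differences.

Let $t$ be the lexicographically largest index with $\epsilon_t\ne0$, and put $D_i=D_{r_i}(g_t)$. Up to a scalar, $g_t=m_i\operatorname{diag}(r_i^{D_i},1)\,m_i'$ with $m_i,m_i'\in GL(2,\mathbf Z_{r_i})$. Put
$$k_i=m_i'^{-1}\begin{pmatrix}1&0\\ r_i^{D_i-1}&1\end{pmatrix}m_i'\in K_{r_i}(D_i-1),\qquad k_i'=g_tk_ig_t^{-1}=m_i\begin{pmatrix}1&0\\ r_i^{-1}&1\end{pmatrix}m_i^{-1}.$$
By (3.1), $k_i$ fixes $\xi g_{t'}$ whenever $t_i'<t_i$. The elements $k_1,k_2$ of $SL(2,\mathbf A_f)$ commute. Hence
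$$\nu(k_1-1)(k_2-1)=\pm\,\xi(k_1'-1)(k_2'-1)\,g_t .$$
By 2.2(a),
$$\operatorname{wt}(p(\nu))\ge\tfrac14\operatorname{wt}\big(p(\xi(k_1'-1)(k_2'-1))\big).$$

The element $k_i'$ lies in the fixed compact set of elements of $G_{r_i}$ of depth $2$. So $\xi(k_1'-1)(k_2'-1)$ ranges over a fixed finite set. In view of 2.2(c), it remains to check that $p$ does not vanish on this set.

In case (A), $\xi$ is a non-zero element of $\mathcal H_0(N)$. By Lemma 1.5, $\xi(k_1'-1)\ne0$. This element lies in $\mathcal H_0(Nr_1^2)$, as one sees by approximating $k_1'$ by a matrix of $SL(2,\mathbf Z[1/r_1])$ congruent to $1$ modulo $N$. Now apply Lemma 1.5 at $r_2$.

In case (B), the Cartan decomposition shows that, up to the action of $K_{r_1}\times K_{r_2}$, the form in question is
$$\big(E_2(z)-r_1^2E_2(r_1^2z)-r_2^2E_2(r_2^2z)+r_1^2r_2^2E_2(r_1^2r_2^2z)\big)dz .$$
Its character takes the value $-\theta j(r_1^2-1)(r_2^2-1)$ on the translation $z\mapsto z+j$. This is non-zero in $\mathbf R/\mathbf Z$ for every $j\ge1$, so the character does not vanish on any congruence subgroup. ∎

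## 4. Biased fractions and a random walk

**4.1. Proposition.** *Let $w_0$ be as in 3.6, $c=w_0^2/25$ and $C_0=600/c$. Let $X$ be sufficiently large and $0<\beta\le1/2$. Let $\mathcal Q\subset(X,2X]$ be a set of $Q$ integers, where*
$$X^{C_0\log(1/\beta)/\log\mathcal L}\le Q\le X^{1/10}. \tag{4.1}$$
*Let $\mathcal X\subset\bigcup_{q\in\mathcal Q}\Sigma_q$. For $t\in\mathcal T$, let $\Psi_t$ be admissible on $\mathcal X$ of type $\psi_t$, where the $\psi_t$ satisfy (3.2). If*
$$\Big|\operatorname*{Avg}_{t\in\mathcal T}\Psi_t(x)\Big|\ge\beta\quad\text{for all }x\in\mathcal X,$$
*then $|\mathcal X|\le XQZ^{-1/4}$.*

The proof occupies the rest of this section. Note that (4.1) implies $\beta\ge1/\mathcal L$, and that $Q$ exceeds any fixed power of $Z$.

**4.2. Cutting the geodesic.** Put $y=Q/X$, and let $\mathcal F$ be the standard fundamental domain of $\Gamma$. For $x\in\Sigma_q$, $q\in\mathcal Q$, choose $\gamma_1,\gamma_3\in\Gamma$ with
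$$z_1:=\gamma_1^{-1}(x+iy)\in\mathcal F,\qquad z_3:=\gamma_3(-x^*+iy)\in\mathcal F .$$
Define $\gamma_2$ by $\gamma_x=\gamma_1\gamma_2\gamma_3$. Then
$$\gamma_1\gamma_2z_3=x+\frac{i}{q^2y},\qquad(\gamma_2\gamma_3)^{-1}z_1=-x^*+\frac{i}{q^2y}. \tag{4.2}$$

**4.2.1. Lemma.** *After discarding $O(XQ/Z)$ fractions, the following statements hold.*

*(a) $|x-\operatorname{Re}\gamma_1i|\ll Zy$ and $|x^*+\operatorname{Re}\gamma_3^{-1}i|\ll Zy$. Each of $\gamma_1,\gamma_3$ takes $O(Z/y)$ values.*

*(b) $\operatorname{dist}(i,\gamma_2i)\le\log T$, where $T=C_1Q^2Z^2$ and $C_1\ge1$ is absolute.*

*(c) Each value of $(\gamma_1,\gamma_2)$, and each value of $(\gamma_2,\gamma_3)$, comes from at most $Z^2$ fractions.*

**Proof.** Suppose that $\operatorname{Im}z_1>Z$. Then there is a fraction $j/k\in[0,1]$ with
$$k<(yZ)^{-1/2},\qquad|x-j/k|<(y/Z)^{1/2}/k .$$
Each of these intervals has length at least $1/q$. Summing over $j$ and $k$, we find $O(q/Z)$ such $x\in\Sigma_q$. The same count applies to $z_3$, since $x\mapsto x^*$ permutes $\Sigma_q$. Discard all these fractions. For the remaining ones, $z_1$ and $z_3$ lie within distance $\log Z+O(1)$ of $i$.

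We use the inequality $|\operatorname{Re}(z-z')|\le\operatorname{Im}z\cdot\sinh\operatorname{dist}(z,z')$. It gives the first two bounds in (a). The points $\gamma_1i$ and $\gamma_3^{-1}i$ lie in a region $|\operatorname{Re}z|\le2$, $y/Z\ll\operatorname{Im}z\le1$, of area $O(Z/y)$. Since the orbit of $i$ is uniformly discrete, this proves (a).

By (4.2), $\operatorname{dist}(z_1,\gamma_2z_3)=\log(q^2y^2)\le\log(4Q^2)$. This gives (b).

Again by (4.2), $|x-\operatorname{Re}\gamma_1\gamma_2i|\ll Z/(XQ)$. So if $a/q$ and $a'/q'$ have the same $(\gamma_1,\gamma_2)$, then
$$|aq'-a'q|\ll ZX/Q .$$
Fix $q,q'$. The equation $aq'-a'q=j$ has at most $\gcd(q,q')$ solutions, and none unless $\gcd(q,q')\mid j$. For $j=0$ the two fractions coincide. The total number of such ordered pairs of fractions is therefore
$$\ll XQ+Q^2\cdot ZX/Q\ll ZXQ .$$
Hence only $O(XQ/Z)$ fractions share their $(\gamma_1,\gamma_2)$ with $Z^2$ or more others. Discard them. Treat $(\gamma_2,\gamma_3)$ in the same way, using $x^*$. ∎

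**4.3. The graph.** Suppose that $|\mathcal X|>XQZ^{-1/4}$. By the lemma and the pigeonhole principle, there is a subset of at least $XQZ^{-1/2}$ fractions on which 4.2.1 holds and
$$\gamma_j\in\Gamma(M)\sigma_j\quad(j=1,2,3),\qquad\operatorname{Re}\Big(\zeta\operatorname*{Avg}_t\Psi_t(x)\Big)\ge\frac{2\beta}{3}. \tag{4.3}$$
Here $\sigma_1,\sigma_2,\sigma_3\in\Gamma$ and $\zeta\in\{\pm1,\pm i\}$ are fixed.

Regard each such $x$ as an edge with *label* $\gamma_2$, joining the left vertex $\gamma_1$ to the right vertex $\gamma_3$. Delete, one after another, all vertices of degree less than $Q^2/Z^2$. By 4.2.1(a) this removes $O(XQ/Z)$ edges. A non-empty bipartite multigraph remains. It has at most $X$ vertices on each side, and all its degrees are at least $Q^2/Z^2$.

Write $\gamma_j=\delta_j\sigma_j$. Then
$$\gamma_x=\delta_1\cdot\sigma_1\delta_2\sigma_1^{-1}\cdot(\sigma_1\sigma_2)\delta_3(\sigma_1\sigma_2)^{-1}\cdot\sigma_1\sigma_2\sigma_3 .$$
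Admissibility and 4.2.1(a) give functions $f_t,f_t'$ of modulus one on the left and right vertices such that
$$\Psi_t(x)=f_t(\gamma_1)\chi_t(\gamma_2)f_t'(\gamma_3)+O(X^{-1/5}),\qquad\chi_t(\delta\sigma_2):=e\big((\psi_t\sigma_1)(\delta)\big).$$
The error term comes from $X^{2/3}Zy\ll X^{-1/5}$.

Let $S_t$ be the mean of $f_t(\gamma_1)\chi_t(\gamma_2)f_t'(\gamma_3)$ over the edges. By (4.3),
$$\operatorname*{Avg}_t|S_t|\ge\beta/2\ge\beta^2. \tag{4.4}$$

**4.4. The bias persists along the walk.** Give each side of the graph the probability measure proportional to the degree. For a function $\phi$ on the right vertices and a left vertex $v$, put
$$(A_t\phi)(v)=\operatorname*{Avg}_{x\text{ at }v}\chi_t(\gamma_2)\phi(\gamma_3).$$
The adjoint $A_t^*$ is given by the same formula with the sides exchanged and $\chi_t$ conjugated. We have $S_t=(A_tf_t',\bar f_t)$. Since $A_tA_t^*$ is positive and $\bar f_t$ is a unit vector, Jensen's inequality gives
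$$\big((A_tA_t^*)^m\bar f_t,\bar f_t\big)\ge\|A_t^*\bar f_t\|^{2m}\ge|S_t|^{2m}\qquad(m\ge1). \tag{4.5}$$

Choose
$$m=\Big\lfloor\frac{\log\mathcal L}{100\log(1/\beta)}\Big\rfloor,\qquad\tau=\mathcal L^{-1/20},\qquad J=\Big\lceil\frac{30\mathcal L}{\log\mathcal L}\Big\rceil .$$
By (4.1),
$$1\le m\ll\log\mathcal L,\qquad m\log Q\ge\frac{C_0\mathcal L}{200},\qquad\beta^{4m}\ge\mathcal L^{-1/25}\ge4\tau. \tag{4.6}$$

Run the stationary simple random walk for $2m$ steps, starting on the left. Let $v,v'$ be its endpoints and $l_1,\dots,l_{2m}$ the labels that it meets. The left side of (4.5) is the expectation of
$$Y_t=f_t(v)\overline{f_t(v')}\prod_{j=1}^m\chi_t(l_{2j-1})\overline{\chi_t(l_{2j})}. \tag{4.7}$$
By (4.4)–(4.6) and convexity, the expectation of $\operatorname{Avg}_tY_t$ is at least $4\tau$. Since $|Y_t|=1$, we have $|\operatorname{Avg}_tY_t|\ge2\tau$ with probability at least $2\tau$.

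Split $\mathcal T$ into $n^6$ blocks of $n^2$ elements each. If $|\operatorname{Avg}_tY_t|\ge2\tau$, then on at least $\tau n^6\ge J$ blocks the mean of $Y_t$ has modulus at least $\tau$. Therefore, *with probability at least $2\tau$, there are $J$ distinct blocks $\mathcal T_1,\dots,\mathcal T_J$ with*
$$\prod_{j=1}^J\Big|\operatorname*{Avg}_{t\in\mathcal T_j}Y_t\Big|^2\ge\tau^{2J}. \tag{4.8}$$

**4.5. The labels are almost independent.** Let $\pi$ be the measure $\Phi_T/T$ on $\Gamma(M)\sigma_2$. Its total mass is $O(1)$. By 4.2.1(b), it gives mass $1/T$ to every label of the graph.

Condition on any past of the walk. By 4.2.1(c) and the lower bound for the degrees, the next label takes a given value with probability at most
$$Z^4/Q^2=C_1Z^6/T .$$
Hence the law of $(l_1,\dots,l_{2m})$ is bounded above by
$$(C_1Z^6)^{2m}\,\pi^{\otimes2m}=X^{o(1)}\,\pi^{\otimes2m}. \tag{4.9}$$

Now fix two left vertices $v,v'$ and $J$ blocks, and regard (4.7) as a function of the labels alone. Expand the left side of (4.8) as a mean over pairs $t_j,t_j'\in\mathcal T_j$, and integrate against $\pi^{\otimes2m}$. Each term has modulus
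$$\Big|\frac1T\sum_{\delta\in\Gamma(M)}\Phi_T(\delta\sigma_2)\,e\big((\psi\sigma_1)(\delta)\big)\Big|^{2m},\qquad\psi=\sum_{j=1}^J(\psi_{t_j}-\psi_{t_j'}).$$
The terms with $t_j=t_j'$ for all $j$ form a proportion $n^{-2J}$. For every other term, (3.2) applies to $\psi$, because the blocks are disjoint. The character $\psi\sigma_1$ has the same weight as $\psi$. By Lemma 2.3, the integral is at most
$$O(1)^{2m}\big(n^{-2J}+T^{-2cm}\big)\le X^{-12+o(1)} .$$
Here we used $\mathcal L^J=X^{30+o(1)}$, and $T^{-2cm}\le Q^{-4cm}\le X^{-12}$, which follows from (4.6).

There are at most $X^2$ choices for $(v,v')$. The number of choices for the blocks is
$$\binom{n^6}{J}\le\Big(\frac{3n^6}{J}\Big)^J=X^{6+o(1)} .$$
Also $\tau^{-2J}=X^{3+o(1)}$. By Markov's inequality, (4.9) and the union bound, the probability that (4.8) holds for some $J$ blocks is at most
$$X^{2+6+3-12+o(1)}=X^{-1+o(1)} .$$
For large $X$ this is less than $2\tau$, contradicting 4.4. Proposition 4.1 is proved. ∎

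## 5. Equidistribution

**5.1. Proof of Theorem 1.3.** By enlarging $C$ we may assume that $X$ is large. Put
$$Q=\big\lceil X^{C_0\log(2/\beta)/\log\mathcal L}\big\rceil .$$
If $Q>X^{1/10}$, the asserted bound is trivial once $C\ge44C_0$. So assume that $Q\le X^{1/10}$. Then $\beta\ge1/\mathcal L$. Suppose that (1.1) fails for all $q$ in a set $\mathcal Q\subset(X,2X]$ of $Q$ integers.

Let $F_1$ be as in 3.5. For each $q\in\mathcal Q$ choose $b$ such that the mean of $F_1$ over $\Sigma_q(b)$ has modulus greater than $\beta$. Since each $g_t$ permutes $\Sigma_q(b)$, the function $\operatorname{Avg}_tF_1(g_tx)$ has the same mean. Hence
$$\Big|\operatorname*{Avg}_tF_1(g_tx)\Big|\ge\beta/2$$
for at least $\beta\varphi(q)/(2M)$ fractions $x\in\Sigma_q(b)$.

There are at most $4M$ families $(g_t)$, and $\varphi(q)\gg X/\mathcal L$. So one family accounts for a set $\mathcal X$ of at least $XQZ^{-o(1)}$ such fractions.

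By 3.5 and 3.6, the functions $\Psi_t(x)=F_1(g_tx)/F(x)$ satisfy the hypotheses of Proposition 4.1, with $\beta/2$ in place of $\beta$. This is a contradiction. There are therefore fewer than $Q$ exceptions, and $\log(2/\beta)\le2\log(1/\beta)$. ∎

Call a set of positive integers *sparse* if it has at most $X^{o(1)}$ elements up to $X$.

**5.2. Corollary.** *Let $\mu$ be a modular pseudo-measure with values in a finite abelian group $W$, with $W_\mu=W$. There is $C=C(\mu)$ with the following property. For $X\ge20$ and $0<\beta\le1/2$, all but $X^{C\log(1/\beta)/\log\log X}$ integers $q\le X$ satisfy*
$$\left|\frac{\#\{x\in\Sigma_q\cap I:\ \mu(\infty,x)=w\}}{\varphi(q)}-\frac{|I|}{|W|}\right|\le\beta \tag{5.1}$$
*for every $w\in W$ and every interval $I\subset[0,1)$. In particular, the left side tends to zero as $q\to\infty$ outside a sparse set.*

**Proof.** We may assume that $X$ is large and $\beta\ge1/\mathcal L$, and we may discard the $q\le\exp(\mathcal L^{1/2})$.

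Use Fourier expansion on $W$ and the Erdős–Turán inequality. For any integer $D\ge1$, the left side of (5.1) is
$$\ll\frac1D+\sum_{|h|\le D}\ \sum_{\chi}\Big|\operatorname*{Avg}_{x\in\Sigma_q}e\big(hx+\chi(\mu(\infty,x))\big)\Big| .$$
Here $\chi$ runs over $\operatorname{Hom}(W,\mathbf R/\mathbf Z)$, and the term $(h,\chi)=(0,0)$ is omitted. Take $D$ to be a large constant multiple of $1/\beta$.

The terms with $\chi=0$ are normalized Ramanujan sums, of modulus at most $D/\varphi(q)$. For $\chi\ne0$ the pseudo-measure $\chi\circ\mu$ has non-zero period group. Apply Theorem 1.3 to it in each dyadic range, with a small constant multiple of $\beta^2$ as the threshold. This involves $O(\mathcal L^2)$ exceptional sets, and that factor is absorbed by enlarging $C$.

For the last assertion, take $\beta=\exp(-\sqrt{\log\log X})$ for the denominators in $(X/2,X]$. ∎

**5.3. Elliptic curves.** Let $E/\mathbf Q$ be an elliptic curve with newform $f=\sum a_je(jz)$, and let $N$ be six times its conductor. Put
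$$\mu_E(\alpha_1,\alpha_2)=2\pi i\int_{\alpha_1}^{\alpha_2}f(z)\,dz .$$
By the Manin–Drinfeld theorem, the values of $\mu_E$ generate a lattice $\Lambda\subset\mathbf C$. It is stable under complex conjugation, and the period group $\Lambda_1$ has finite index in it. Let $[x]^+$ and $[x]^-$ be the real and imaginary parts of $\mu_E(\infty,x)$, divided by generators of $\operatorname{Re}\Lambda$ and $\operatorname{Im}\Lambda$.

**Corollary.** *The conclusions of 5.2 hold for $\mu_E$ modulo $k\Lambda$, for every $k$ prime to $[\Lambda:\Lambda_1]$.*

*In particular, let $\ell$ be an odd prime with $E[\ell]$ irreducible, and let $j\ge1$. As $q\to\infty$ outside a sparse set, the triples*
$$\big(x,\ [x]^+\bmod\ell^j,\ [x]^-\bmod\ell^j\big),\qquad x\in\Sigma_q,$$
*become equidistributed in $[0,1)\times(\mathbf Z/\ell^j)^2$.*

**Proof.** The first statement is immediate. For the second, we must show that $\ell\nmid[\Lambda:\Lambda_1]$.

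Let $r\equiv1\pmod N$ be prime. The Hecke correspondence $T_r$ sends each cusp to $r+1$ cusps which are $\Gamma_1(N)$-equivalent to it. Hence $(a_r-r-1)\Lambda\subset\Lambda_1$.

Suppose that $a_r\equiv r+1\pmod\ell$ for all such $r$. The restriction of $E[\ell]$ to the $N$-th cyclotomic field is semisimple. By Chebotarev's theorem, it then has a non-zero fixed vector. By irreducibility the restriction is trivial, so the Galois image is abelian. The two eigenlines of complex conjugation are then Galois stable, a contradiction. ∎

If $\ell$ is also a prime of good reduction, our normalization differs from the one by Néron periods only by $\ell$-adic units. Indeed, $E$ has no $\ell$-isogeny, and the Manin constant is prime to $\ell$ by [Maz]. The corollary thus proves the conjecture of Mazur and Rubin outside a sparse set of denominators.

**5.4. Corollary.** *Let $\theta$ be irrational. As $q\to\infty$ outside a sparse set, the pairs $(x,\theta s(x))$, $x\in\Sigma_q$, become equidistributed in $(\mathbf R/\mathbf Z)^2$. The same holds for the pairs $(x,\theta[x]^\pm)$.*

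**Proof.** Enumerate the non-trivial characters of $(\mathbf R/\mathbf Z)^2$. Each Weyl sum is either a Ramanujan sum or a sum of the form (1.1).

For $q\in(X,2X]$, apply Theorem 1.3 to the first $j(X)$ characters with $\beta=1/j(X)$. If $j(X)\to\infty$ slowly enough, the union of the exceptional sets is sparse. Weyl's criterion applies outside it. ∎

**5.5. Remark.** The number of exceptional denominators is used only in Section 4. It makes the degree of the graph comparable, up to powers of $Z$, with the number of possible labels. With a single denominator, the degree is only about the square root of that number, and (4.9) fails. Showing that the exceptional set is finite would require an argument that overcomes this loss.

## References

[BeVa] M. Bekka, A. Valette. *Kazhdan's property (T) and amenable representations.* Math. Z. 212 (1993), 293–299.

[BGK] J. Bourgain, A. Glibichuk, S. Konyagin. *Estimates for the number of sums and products and for exponential sums in fields of prime order.* J. London Math. Soc. 73 (2006), 380–398.

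[CDT] F. Calegari, V. Dimitrov, Y. Tang. *The unbounded denominators conjecture.* J. Amer. Math. Soc. 38 (2025). arXiv:2109.09040.

[CoNo] P. Constantinescu, A. C. Nordentoft. *Residual equidistribution of modular symbols and cohomology classes for quotients of hyperbolic $n$-space.* arXiv:2010.12403.

[HeYa] W. He, X. Yan. *Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values.* arXiv:2612.21606.

[Iw] H. Iwaniec. *Spectral methods of automorphic forms.* 2nd ed., AMS, 2002.

[KiLe] T. Kim, J. Lee. *Fixed denominator central limit theorems.* arXiv:2612.32020.

[LeSu] J. Lee, H.-S. Sun. *Dynamics of continued fractions and distribution of modular symbols.* arXiv:1902.06277.

[Ma] Yu. Manin. *Parabolic points and zeta-functions of modular curves.* Math. USSR Izvestiya 6 (1972), 19–64.

[MaMar1] Yu. Manin, M. Marcolli. *Continued fractions, modular symbols, and non-commutative geometry.* Selecta Math. 8 (2002), 475–521.

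[MaMar2] Yu. Manin, M. Marcolli. *Modular shadows and the Lévy–Mellin $\infty$-adic transform.* arXiv:math/0703718.

[Maz] B. Mazur. *Rational isogenies of prime degree.* Invent. Math. 44 (1978), 129–162.

[MazRu] B. Mazur, K. Rubin. *Arithmetic conjectures suggested by the statistical behavior of modular symbols.* arXiv:1910.12798.

[My] G. Myerson. *Dedekind sums and uniform distribution.* J. Number Theory 28 (1988), 233–239.

[PeRi] Y. Petridis, M. Risager. *Arithmetic statistics of modular symbols.* arXiv:1703.09526.

[RaGr] H. Rademacher, E. Grosswald. *Dedekind sums.* Carus Math. Monographs 16, MAA, 1972.

[Se] A. Selberg. *On the estimation of Fourier coefficients of modular forms.* Proc. Sympos. Pure Math. 8, AMS, 1965, 1–15.

[Sh] I. Shkredov. *On some results of Korobov and Larcher and Zaremba's conjecture.* arXiv:2603.14116.

[Va] I. Vardi. *A relation between Dedekind sums and Kloosterman sums.* Duke Math. J. 55 (1987), 189–197.

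[Wo] K. Wohlfahrt. *An extension of F. Klein's level concept.* Illinois J. Math. 8 (1964), 529–535.
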